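# Overtwisted oranges with parameters, and tight contact manifolds containing a plastikstufe

Claude

*Autonomous unpublished manuscript*

**Abstract.** Honda and Huang proved that an overtwisted orange $\mathcal O$ forces a contact manifold to be overtwisted. We study the same question for products $\mathcal O\times Q$ with a closed manifold $Q$, which include all plastikstufes. The product forces overtwistedness if $Q$ is nonpositively curved with left-orderable fundamental group. It has a tight neighbourhood if $\pi_2(Q)\otimes\mathbb Q\neq0$. For surfaces this is a complete answer: $\mathcal O\times Q$ forces overtwistedness if and only if $\chi(Q)\le0$. In particular, in every odd dimension at least 7 there are tight open contact manifolds containing a plastikstufe, contrary to published claims.

## 1. Introduction

"Overtwisted" is meant in the sense of Borman–Eliashberg–Murphy [BEM], and "tight" means not overtwisted.

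Let $(Y,\alpha)$ be a contact manifold and $Q$ a closed connected Riemannian manifold. Give $Y\times T^*Q$ the contact form $\alpha+\lambda$, where $\lambda=p\,dq$, and write $D^*_\delta Q=\{|p|<\delta\}$. For a compact set $K\subset Y$, we say that $K\times Q$ *forces overtwistedness* if all its neighbourhoods in $Y\times T^*Q$ are overtwisted. Rescaling $p$ shows that this does not depend on the choice of contact form $\alpha$.

The main example is Honda and Huang's overtwisted orange $K=\mathcal O$, a compact contractible $(k+1)$-dimensional subset of a contact $(2k+1)$-manifold. For $k=1$ it is the overtwisted disc
$$D_{\rm ot}=\{z=0,\ r\le\pi\}\subset(\mathbb R^3,\ \alpha_{\rm ot}=\cos r\,dz+r\sin r\,d\vartheta).$$
The product $D_{\rm ot}\times Q$ is Niederkrüger's *plastikstufe with core $Q$* [Ni]. It is a special case of a bordered Legendrian open book, or bLob [MNW].

### Previous results

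- The orange theorem of Honda–Huang [HH, §7.1] says that $\mathcal O$ forces overtwistedness. This is the case where $Q$ is a point.
- Casals–Murphy–Presas [CMP], using [MNPS], proved that a contact manifold is overtwisted if it contains a plastikstufe that has spherical core, lies in a ball, and has trivial rotation.
- Huang [Hu, Theorem 1.2] asserted that every plastikstufe forces overtwistedness, and raised the question for bLobs in dimensions above 5. From his assertion, the corollary to the orange theorem in [HH, §7.1] concludes that $\mathcal O\times Q$ forces overtwistedness for every $Q$.
- Chiang–Niederkrüger-Eid [CN] found several points of Huang's proof unclear. Extending [Ad], they gave an explicit proof when the core is a torus.
- Murphy–Niederkrüger–Plamenevskaya–Stipsicz [MNPS] asked whether a neighbourhood of an arbitrary plastikstufe or bLob contains a large ball of $\mathbb R^3_{\rm ot}\times\mathbb R^{2m}$. Such balls are overtwisted by [CMP].

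### New results

**Theorem A.** *Let $(Y,\alpha)$ be a contact manifold of dimension at least 3 whose contact structure is trivial as a symplectic vector bundle. Let $Y_0\subset Y$ be open and relatively compact. If $\pi_2(Q)\otimes\mathbb Q\ne0$, then $Y_0\times D^*_\delta Q$ is tight for all sufficiently small $\delta>0$.*

Here $Y_0$ may be overtwisted.

**Theorem B.** *Let $(Y,\alpha)$ be overtwisted. Suppose that $Q$ has nonpositive sectional curvature and that $\pi_1(Q)$ is left-orderable. Then every neighbourhood of $Y\times Q$ in $Y\times T^*Q$ is overtwisted.*

**Corollary C.** *Let $\mathcal O$ be the overtwisted orange of any dimension.*

1. *The product $\mathcal O\times Q$ forces overtwistedness if $Q$ is as in Theorem B. It has a tight neighbourhood if $\pi_2(Q)\otimes\mathbb Q\neq0$.*
2. *If $Q$ is a surface, then $\mathcal O\times Q$ forces overtwistedness if and only if $\chi(Q)\le0$.*
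3. *In every dimension $2n+1\ge7$ there is a tight contact manifold containing a plastikstufe, and hence a bLob.*

Thus the orange theorem extends to a class of parameter spaces much larger than tori, but it does not extend to all of them. Both [Hu, Theorem 1.2] and the corollary in [HH, §7.1] are false as stated, and the question of [MNPS] has a negative answer. Part 2 settles the problem for all plastikstufes in dimension 7. This is the lowest dimension in which a plastikstufe can have a tight neighbourhood, since in dimension 5 the core is a circle.

Our tight examples are open manifolds. We do not construct closed ones, and we do not decide the remaining cores, such as $S^m$ with $m\geq3$.

### Method

The symplectization of an overtwisted ball contains a Lagrangian torus with zero Maslov class. Suppose such a torus lies over $Y_0\times D^*_\delta Q$. We immerse a stabilization of $Y_0$ in a standard sphere, which produces double points. We then remove them by multiplying with more circles and pushing points of $Q$ around essential 2-spheres. The cost of this operation is proportional to $\delta$ and independent of the torus. The result is an embedded Maslov-zero torus in some $\mathbb C^l\times T^*N$, which is impossible.

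Related Lagrangians in overtwisted symplectizations appear in [Mu, DR]. Our use of $\pi_2(Q)$ was suggested by the vanishing of twisted symplectic homology [Ri, AFO] and by stable displacement of non-Lagrangian submanifolds [Po]. Thin neighbourhoods of contact submanifolds were shown to be tight in [HMP]. Theorem B develops the idea of unrolling the core from [Hu, CN], using an ordering argument that goes back to [Fa].

## 2. Conventions and quoted results

Write $\mathbb T=\mathbb R/\mathbb Z$. Hamiltonian vector fields are defined by $i_{X_H}\omega=-dH$. The symplectization of $(Y,\alpha)$ is $SY=((0,\infty)\times Y,\ d(t\alpha))$.

An equidimensional contact immersion $\iota:Y\to S^{2l-1}$, with $\iota^*\alpha_{\rm std}=h\alpha$ and $h>0$, induces a symplectic immersion
$$S\iota:SY\to S(S^{2l-1})=\mathbb C^l\setminus0,\qquad (t,y)\mapsto(t/h(y),\iota(y)).$$

A *grading* of a symplectic manifold is a homotopy class of trivializations of the square of its complex determinant line. It gives each Lagrangian immersion of $L$ a Maslov class in $H^1(L;\mathbb Z)$, invariant under Lagrangian regular homotopy. On the boundary of a disc, this class equals the usual Maslov index of the disc, whatever the grading. Contractible manifolds have a unique grading. We grade cotangent bundles by their vertical polarization, and products by the product grading.

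We use the following results.

**(F1)** [BEM, Theorem 1.1] An almost contact structure that is genuine near a closed set is homotopic, relative to that set, to a contact structure.

**(F2)** [BEM, Corollary 1.4] Any contact structure on a neighbourhood of a closed $(2n+1)$-ball embeds, near that ball, into every overtwisted contact $(2n+1)$-manifold.

**(F3)** (Gromov; see [EM, §16.1]) Isocontact immersions of positive codimension satisfy the $h$-principle. In particular, a contact $(2k+1)$-manifold with trivial contact bundle has a contact immersion into $S^{2k+3}$ with trivial conformal symplectic normal bundle.

**(F4)** Let $W$ be the completion of a Liouville domain with $c_1|_{\pi_2(W)}=0$. Every displaceable embedded Lagrangian torus in $W$ bounds a disc of nonzero Maslov index.

This is the torus case of Ginzburg's Maslov class rigidity theorem for stable coisotropic submanifolds [Gi], which extends results of Viterbo [Vi] and Kerman [Ke]. Every compact subset of $\mathbb C^l\times T^*N$ is displaceable when $l\geq1$. So for closed $N$, this manifold contains no embedded Lagrangian torus with zero Maslov class.

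**(F5)** [CN, Theorem A] There is a constant $C_{\rm OT}$ with the following property. A contact manifold of dimension $2\nu+3\geq5$ is overtwisted if, for some $C>C_{\rm OT}$, it contains an embedded hypersurface $D^2_{\le\pi}\times(-C,C)^{2\nu}$ on which the contact structure induces
$$\ker\Big(r\sin r\,d\vartheta-\sum_{j=1}^\nu\tau_j\,d\sigma_j\Big).$$

Theorem A uses only (F1)–(F4). Theorem B uses (F2) and (F5).

## 3. A Lagrangian torus over an overtwisted ball

**Lemma 1.** *Every overtwisted contact manifold of dimension $2n+1\ge5$ contains an open ball $B$ such that $SB$ contains an embedded Lagrangian torus with zero Maslov class.*

*Proof.* Let $\Delta$ be a small round $n$-disc about the barycentre $x_*$ of the simplex $\{x\in\mathbb R_{>0}^{n+1}:\sum x_j=1\}$. Give $N=\mathbb T^{n+1}\times\Delta$ the contact form $\beta=\sum x_j\,d\theta_j$, and put $T_0=\mathbb T^{n+1}\times\{x_*\}$.

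Choose a $\mathbb T^{n+1}$-invariant frame $e$ of $TN$, consisting of the Reeb field and a symplectic frame of $\ker\beta$. The torus $\{1\}\times T_0\subset SN$ is Lagrangian. By invariance, its Maslov class vanishes for the grading defined by $e$.

We first construct a smooth embedding $f:N\to\mathbb R^{2n+1}$ such that $df(e):T_0\to GL(2n+1,\mathbb R)$ is null-homotopic. Start with
$$f_0(\theta,x)=(\sqrt{x_j}\,e^{2\pi i\theta_j})_j\in S^{2n+1}\setminus\{\mathrm{pt}\}\cong\mathbb R^{2n+1}.$$
Add the outward normal of the sphere to $df_0(e)$. Along $T_0$, the resulting frame of $\mathbb R^{2n+2}$ is $\operatorname{diag}(e^{2\pi i\theta_j})$ times a constant matrix. The diagonal factor is homotopic to rotation through $2\pi\sum\theta_j$ in a single plane.

Since $n\ge2$, we can let $\rho(\theta)$ be the rotation of $\Delta$ about $x_*$ through $2\pi\sum\theta_j$ in a fixed 2-plane. Put $f(\theta,x)=f_0(\theta,\rho(\theta)x)$. Up to homotopy and a constant matrix, the stabilized frame $df(e)$ factors through $\theta\mapsto\sum\theta_j\in\mathbb T$. On that circle it represents twice the generator of $\pi_1SO(2n+2)=\mathbb Z/2$, so it is null-homotopic. The inclusion $SO(2n+1)\to SO(2n+2)$ is $2n$-connected and $\dim T_0=n+1<2n$. Hence $df(e)$ itself is null-homotopic.

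It follows that $f_*e$ extends from a neighbourhood of $f(T_0)$ to a frame of $\mathbb R^{2n+1}$. This frame defines a trivialized almost contact structure, equal to $f_*\ker\beta$ near $f(T_0)$. Apply (F1) relative to a smaller closed neighbourhood, carrying the trivialization along the homotopy. We obtain a contact structure on $\mathbb R^{2n+1}$ whose symplectization contains a Maslov-zero Lagrangian torus over $f(T_0)$. Finally, apply (F2) to a ball containing $f(T_0)$. ∎

## 4. Removing double points

**Proposition 2.** *Let $\iota:(Y,\alpha)\to S^{2l-1}$ be an equidimensional contact immersion, and grade $SY$ by pull-back under $S\iota$. Let $K\subset Y$ be compact, and suppose $\pi_2(Q)\otimes\mathbb Q\ne0$. For all sufficiently small $\delta>0$, the manifold*
$$(SY\times T^*Q,\ d(t\alpha)+\delta\,d\lambda)$$
*contains no embedded Lagrangian torus $L$ such that*

- *$L\subset\{y\in K,\ |p|\le t\}$,*
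- *the projection $L\to Q$ is null-homotopic, and*
- *the Maslov class of $L$ vanishes.*

*Proof.* Put $E=Q\times\mathbb T$ with the product metric, so that $m=\dim E\ge3$. Steps 1–3 make no reference to $L$, and they determine how small $\delta$ must be.

### Step 1. Pushing balls around spheres

Every $x_0\in E$ has a closed ball neighbourhood $B$ and a smooth family of diffeomorphisms $\psi_{u,s}$ of $E$, for $(u,s)\in[0,1]\times\mathbb T$, with these properties:

- $\psi_{0,s}=\psi_{u,0}=\mathrm{id}$, and $\psi_{1,s}|_B=\mathrm{id}$;
- the sphere $(u,s)\mapsto\psi_{u,s}(x_0)$ has infinite order in $\pi_2(E)$.

To see this, take an element of infinite order in $\pi_2(E,x_0)$. Since $\pi_1SO(m)=\mathbb Z/2$, twice this element lifts to the orthonormal frame bundle. Represent the lift by a smooth family of frames $z(u,s)$, equal to a fixed frame $z_0$ near the boundary of $[0,1]^2$.

For small $\rho>0$, the maps $e_{u,s}=\exp\circ z(u,s)$ embed the ball $D^m(2\rho)$ in $E$. Cut off the vector fields $(\partial_ue_{u,s})\circ e_{u,s}^{-1}$ by a fixed bump function on $D^m(2\rho)$ that equals 1 on $D^m(\rho)$, and integrate in $u$. This gives $\psi_{u,s}$, with $B=e_{0,0}(D^m(\rho))$.

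Choose finitely many such pairs $(B_i,\psi^i)$ so that the interiors of the $B_i$ cover $E$. Choose disjoint closed arcs $J_i\subset\mathbb T$ and closed subarcs $I_i\subset\operatorname{int}J_i$. Let $u_i:\mathbb T\to[0,1]$ be smooth, supported in $\operatorname{int}J_i$, and equal to 1 near $I_i$.

For $(a,s)\in\mathbb T^2$, consider the following isotopy of $E$, with time $\tau\in[0,1]$. It is $\psi^i_{\tau u_i(a),s}$ if $a\in J_i$, and the identity if $a$ lies in no $J_i$. Let $X_\tau(x,a,s)$ be its generating vector field, which is smooth in all variables.

We also need a smooth function $G:E\times\mathbb T\to\mathbb R$ with
$$\partial_aG(x,a)=1\qquad\text{for }(x,a)\notin\bigcup_iB_i\times I_i.\tag{1}$$
Take a partition of unity $\chi_i$ subordinate to the interiors of the $B_i$, and functions $b_i$ supported in $I_i$ with integral 1. The function $1-\sum_i\chi_i(x)b_i(a)$ has mean zero in $a$. Let $G$ be its primitive in $a$ with $G(x,0)=0$.

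### Step 2. Distinguishing the sheets of $\iota$

Fix a complete metric on $Y$ and a compact neighbourhood $K'$ of $K$. Since $\iota$ is locally injective, the set
$$\mathcal D=\{(y,y')\in K'\times K':y\ne y',\ \iota(y)=\iota(y')\}$$
is compact. Cover it by finitely many products $U_j\times U_j'$, $1\le j\le d$, where $U_j$ and $U'_j$ are open with disjoint compact closures. Choose smooth functions $f_j:Y\to[0,1]$ equal to 0 near $\overline{U_j}$ and to 1 near $\overline{U'_j}$.

Fix $\eta>0$ so small that $K'$ contains the $2\eta$-neighbourhood of $K$ and the following holds:

**(2)** For every $(y,y')\in\mathcal D$, some $f_j$ equals 0 on the $3\eta$-ball about $y$ and 1 on the $3\eta$-ball about $y'$.

### Step 3. The Hamiltonians and the choice of $\delta$

Work on $SY\times T^*(E\times\mathbb T^{2d})$ with the form $d(t\alpha)+\delta\,d\lambda$. Denote the coordinates on $\mathbb T^{2d}$ by $(a_j,s_j)$, their momenta by $(p_{a_j},p_{s_j})$, and the momentum on $E$ by $p$. For constants $A_j>0$, define
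$$H_{j,\tau}=\delta f_j(y)\,\langle p,X_\tau(x,a_j,s_j)\rangle,\qquad F_j=-\delta f_j(y)\,A_j\,t\,G(x,a_j).$$
Run the flows of $H_1,F_1,\dots,H_d,F_d$ in this order, each for unit time. We start from
$$Z=\{y\in K,\ |p|\le t,\ p_{a_j}=p_{s_j}=0\text{ for all }j\}.$$

A Hamiltonian $\delta h$ has vector field $X_h^{T^*}+\delta X_h^{SY}$, where the two partial Hamiltonian fields are computed with $d\lambda$ and $d(t\alpha)$ respectively. So the equations of motion extend smoothly to $\delta=0$. At $\delta=0$ the variables $(t,y)$ are constant. The flows are then cotangent lifts of isotopies of a closed manifold, or fibrewise translations, so they exist throughout.

Multiplying $t$ and all momenta by a positive constant multiplies both the symplectic form and the Hamiltonians by that constant. Hence the flows commute with this scaling. The slice $Z\cap\{t=1\}$ is compact.

Choose the $A_j$ inductively. Once $A_1,\dots,A_{j-1}$ are fixed, consider the system with $\delta=0$. The value of $|p_{a_j}|/t$ at the end of the flow of $H_j$ is bounded over all trajectories from $Z$. Take $A_j$ strictly larger than this bound.

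By continuous dependence on $\delta$ over the compact slice, and then by scaling, the following holds for all sufficiently small $\delta>0$. Every trajectory from $Z$ exists throughout, and:

**(3)** its $Y$-component stays at distance less than $\eta$ from its initial value;

**(4)** for each $j$, we have $|p_{a_j}|<A_jt$ at the end of the flow of $H_j$.

Fix such a $\delta$. Suppose, for contradiction, that a torus $L$ as in the statement exists.

### Step 4. A circle bundle

Let $\widetilde Q$ be the universal cover of $Q$, and put $\widetilde E=\widetilde Q\times\mathbb T$. Lift $L$ to $SY\times T^*\widetilde Q$, and multiply it by the zero section of $T^*\mathbb T$. This gives an embedded Maslov-zero Lagrangian torus $\Lambda\subset SY\times T^*\widetilde E$.

Lift the functions and vector fields above to $\widetilde E$, keeping their names. Let $\widetilde\psi^i_{u,s}$ be the lifted isotopies starting at the identity. Choose a compact set $\mathcal C\subset\widetilde E$ whose interior contains the projections of all trajectories starting on $\Lambda\times\mathbb T^{2d}$. Let $\mathcal B$ be the finite set of pairs $(i,\widetilde B)$ in which $\widetilde B$ is a lift of $B_i$ meeting $\mathcal C$.

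For such a pair, $\widetilde\psi^i_{u,0}$ is the identity. By continuity in $s$, each $\widetilde\psi^i_{1,s}$ is therefore the identity on $\widetilde B$. So each point of $\widetilde B$ traces a sphere $S_{i,\widetilde B}$ under $\widetilde\psi^i_{u,s}$. By Step 1 and the Hurewicz theorem, its projection to $\widetilde Q$ has infinite order in $H_2(\widetilde Q;\mathbb Z)$.

Choose a compact connected smooth domain $\Omega\subset\widetilde Q$ so large that

- the map $L\to\Omega$ is null-homotopic, and
- $\operatorname{int}\Omega\times\mathbb T$ contains $\mathcal C$ and all the sets $\widetilde\psi^i_{u,s}(\widetilde B)$ with $(i,\widetilde B)\in\mathcal B$.

The finitely many projected spheres have infinite order in the finitely generated group $H_2(\Omega;\mathbb Z)$. Hence some class $e\in H^2(\Omega;\mathbb Z)$ is nonzero on each of them. Let $\pi:P\to\Omega\times\mathbb T$ be the principal $\mathbb T$-bundle whose Euler class is the pull-back of $e$. It is trivial over $\Lambda$.

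Let $V$ generate the circle action on $P$, choose a connection form $\gamma$, and let $\mu:T^*P\to\mathbb R$ be evaluation on $V$. The connection gives
$$T^*P=\pi^*T^*(\Omega\times\mathbb T)\times\mathbb R_\mu,\qquad\lambda_P=\lambda+\mu\gamma.\tag{5}$$

Let $(i,\widetilde B)\in\mathcal B$ and $x\in\widetilde B$. The holonomy around the loop $u\mapsto\widetilde\psi^i_{u,s}(x)$ is an element of $\mathbb T$. As a function of $s$, its degree is $\pm\langle e,S_{i,\widetilde B}\rangle$. So the holonomy equals
$$\ell_{i,\widetilde B}\,s+g_{i,\widetilde B}(x,s),\qquad\ell_{i,\widetilde B}\in\mathbb Z\setminus\{0\},\tag{6}$$
for a smooth real-valued function $g_{i,\widetilde B}$ on $\widetilde B\times\mathbb T$.

The compact sets $\widetilde B\times I_i\times\mathbb T$ are pairwise disjoint. Choose a smooth real function $g(x,a,s)$ on $(\Omega\times\mathbb T)\times\mathbb T^2$ that equals $g_{i,\widetilde B}(x,s)$ on each of them.

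### Step 5. Lifting the torus and the flows

Let $\widehat\Lambda\subset SY\times T^*P$ be the preimage of $\Lambda$ in $\{\mu=0\}$. It is an embedded Lagrangian, diffeomorphic to $\Lambda\times\mathbb T$, and so it is a torus.

Its Maslov class vanishes. Indeed, along $\mu=0$, formula (5) splits the ambient tangent bundle symplectically into the pull-back of the tangent bundle downstairs and the plane $\langle V,\partial_\mu\rangle$. In this splitting, $T\widehat\Lambda=T\Lambda\oplus\mathbb RV$. The vertical polarization is the one downstairs plus $\mathbb R\partial_\mu$. So the Maslov class of $\widehat\Lambda$ is the pull-back of that of $\Lambda$.

Let $\theta$ be the fibre coordinate in a trivialization $\widehat\Lambda\cong\Lambda\times\mathbb T$. In a Weinstein neighbourhood of $\widehat\Lambda$, let $\widehat\Lambda_\kappa$ be the graph of $\kappa\,d\theta$. The Hamiltonian field of $\mu$ is $\delta^{-1}V$, and $d\theta(V)=1$. Hence $\mu=\pm\kappa/\delta+O(\kappa^2)$ on $\widehat\Lambda_\kappa$. For small $\kappa>0$, therefore,
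$$\mu\ne0\quad\text{everywhere on }\widehat\Lambda_\kappa.\tag{7}$$

Let $\widehat X_\tau$ be the horizontal lift of $X_\tau$, and write $\widehat p$ for the momentum on $P$. On $SY\times T^*(\operatorname{int}P\times\mathbb T^{2d})$, define
$$\widehat H_{j,\tau}=\delta f_j(y)\langle\widehat p,\widehat X_\tau(\cdot,a_j,s_j)\rangle,$$
$$\widehat F_j=-\delta f_j(y)\big(A_jtG(x,a_j)+\mu\,g(x,a_j,s_j)\big).$$
Let $\Theta$ be the composition of their time-one flows, in the same order as before, wherever it is defined. These Hamiltonians are invariant under the circle action on $P$, so their flows preserve $\mu$.

On $\mu=0$, the term containing $g$ only moves points along the circle orbits. So the trajectories from $\widehat\Lambda\times\mathbb T^{2d}$ project to the trajectories of Step 3. They exist throughout, lie over $\operatorname{int}\mathcal C$, and satisfy (3) and (4).

These are open conditions on a compact family of trajectories. We can therefore fix $\kappa>0$ so small that (7) holds and every trajectory from $\widehat\Lambda_\kappa\times\mathbb T^{2d}$ has the following properties. It exists throughout, lies over $K'$ and over $\mathcal C$, satisfies (3), and satisfies
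$$|p_{a_j}|+|\mu|\max|\partial_ag|<A_jt\quad\text{at the end of the flow of }\widehat H_j,\text{ for each }j.\tag{8}$$

### Step 6. The sheets are separated

**Claim.** *Consider a trajectory from $\widehat\Lambda_\kappa\times\mathbb T^{2d}$. If $f_j=0$ near its whole $Y$-component, then it ends with $(p_{a_j},p_{s_j})=(0,0)$. If $f_j=1$ near its whole $Y$-component, then it ends with $(p_{a_j},p_{s_j})\ne(0,0)$.*

Only $\widehat H_j$ and $\widehat F_j$ depend on $(a_j,s_j)$. So the two momenta vanish before these two flows and are constant after them. This proves the first assertion.

Now suppose $f_j=1$, and write $(a,s)=(a_j,s_j)$. The flow of $\widehat H_j$ is then the cotangent lift of the flow of $\widehat X_\tau$ on $P\times\mathbb T^{2d}$. Let $x\in\mathcal C$ be the base point at the end of this flow. During the flow of $\widehat F_j$, the quantities $t,x,a,s,\mu$ are constant. That flow adds
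$$A_jt\,\partial_aG+\mu\,\partial_ag\ \text{ to }p_a,\qquad\mu\,\partial_sg\ \text{ to }p_s.\tag{9}$$

*Case 1: $(x,a)$ lies over no $B_i\times I_i$.* By (1), (8) and (9), the final value of $p_a$ is positive.

*Case 2: $a\in I_i$ and $x\in\widetilde B$ for a lift $\widetilde B$ of $B_i$.* Then $(i,\widetilde B)\in\mathcal B$. Since $\widetilde\psi^i_{1,s}$ is a diffeomorphism fixing $x$, the flow of $\widehat H_j$ also began over $x$. By (6), the time-one map of $\widehat X_\tau$ sends the tangent vector $\partial_s$ to
$$\partial_s+(\ell_{i,\widetilde B}+\partial_sg)V.$$
A cotangent lift preserves the pairing between covectors and vectors, and initially $p_s=0$. So at the end of the flow of $\widehat H_j$,
$$p_s=-\mu(\ell_{i,\widetilde B}+\partial_sg).$$
By (9), the final value is $p_s=-\mu\,\ell_{i,\widetilde B}$. This is nonzero by (6) and (7). The claim follows.

### Step 7. The contradiction

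Put $L'=\Theta(\widehat\Lambda_\kappa\times\mathbb T^{2d})$. This is an embedded Lagrangian torus. It is Lagrangian isotopic to $\widehat\Lambda\times\mathbb T^{2d}$, so its Maslov class vanishes.

The symplectic immersion
$$S\iota\times\mathrm{id}:SY\times T^*(\operatorname{int}P\times\mathbb T^{2d})\to\mathbb C^l\times T^*(\operatorname{int}P\times\mathbb T^{2d})$$
preserves gradings. We show that it is injective on $L'$.

Suppose two distinct points of $L'$ have the same image. Their cotangent components agree, and their $Y$-components $y,y'\in K'$ satisfy $\iota(y)=\iota(y')$. If $y=y'$, their $t$-coordinates agree too, so the points coincide. Hence $(y,y')\in\mathcal D$.

By (3), the two trajectories stay within $2\eta$ of $y$ and $y'$ respectively. By (2), some $f_j$ equals 0 near the first and 1 near the second. By the claim, the two points have different momenta $(p_{a_j},p_{s_j})$, a contradiction.

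Let $N$ be the product of the double of $P$ with $\mathbb T^{2d}$; if $P$ is closed, use $P$ itself. After rescaling the cotangent fibres by $\delta$, the image of $L'$ is an embedded Lagrangian torus in $\mathbb C^l\times T^*N$ with zero Maslov class. This contradicts (F4). ∎

## 5. Proof of Theorem A

Let $\dim Y=2k+1$. Choose relatively compact open sets $Y_0\Subset Y_1\Subset Y_2\Subset Y$. By (F3) and the contact neighbourhood theorem, for small $\varepsilon>0$ there is an equidimensional contact immersion
$$(Y_2\times D^2(\varepsilon),\ \alpha+\lambda_0)\to S^{2k+3},$$
where $\lambda_0$ is the radial Liouville form.

Take a small figure-eight curve in $D^2(\varepsilon)$ with signed area zero and rotation number zero. Thicken it to a symplectic immersion $j:D^*_\rho\mathbb T\to D^2(\varepsilon)$. Then $\lambda-j^*\lambda_0=dh$ for a function $h$, which we can make as small as we like by shrinking the curve and $\rho$.

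If $\phi$ denotes the Reeb flow of $\alpha$, the map
$$(y,w)\mapsto(\phi^{h(w)}(y),j(w))$$
sends $Y'=Y_1\times D^*_\rho\mathbb T$ into $Y_2\times D^2(\varepsilon)$. It pulls $\alpha+\lambda_0$ back to $\alpha+\lambda$. Composing, we obtain an equidimensional contact immersion $\iota:Y'\to S^{2k+3}$. Take $\delta$ small enough for Proposition 2, applied to $\iota$ and $K=\overline{Y_0}\times\mathbb T$.

Suppose $U=Y_0\times D^*_\delta Q$ is overtwisted. The substitution $p\mapsto tp/\delta$ identifies $SU$ with
$$\{y\in Y_0,\ |p|<t\}\subset(SY\times T^*Q,\ d(t\alpha)+\delta\,d\lambda).$$
Lemma 1 gives a ball $B\subset U$ and a Maslov-zero Lagrangian torus $L_0\subset SB$. Its product with the zero section of $D_\rho^*\mathbb T$ is an embedded Lagrangian torus
$$L=L_0\times\mathbb T\subset SY'\times T^*Q.$$
This torus lies over $K$ and satisfies $|p|\le t$. Its projection to $Q$ factors through $B$, so it is null-homotopic.

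The Maslov class of $L$ vanishes on loops in $L_0\times\{\mathrm{pt}\}$, because they bound discs of Maslov index zero in $SB\times\{\mathrm{pt}\}$. It remains to consider the loop $\{\mathrm{pt}\}\times\mathbb T$. Along it, the map into $Y_2\times D^2(\varepsilon)$ acts on the contact bundles by $d\phi^h\oplus dj$. The first summand can be deformed to the identity by scaling $h$ to zero. So the Maslov index of this loop is twice the rotation number of the figure-eight, which is zero.

Thus $L$ contradicts Proposition 2, and $U$ is tight. ∎

## 6. Proof of Theorem B

Let $\dim Y=2k+1$ and $m=\dim Q$. The case $m=0$ is trivial, so assume $m\geq1$. Let $\mathcal U$ be a neighbourhood of $Y\times Q$, and fix $C>C_{\rm OT}$.

By (F2), $Y$ contains a copy of a neighbourhood of
$$D_{\rm ot}\times[-C,C]^{2k-2}\subset(\mathbb R^3\times T^*\mathbb R^{k-1},\ \alpha_{\rm ot}+\lambda).$$
Rescale the fibres of $T^*Q$ by the ratio of the two contact forms. We may then assume that, for some $\varepsilon>0$, the set $\mathcal U$ contains
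$$D^2_{\le\pi}\times(-\varepsilon,\varepsilon)_z\times[-C,C]^{2k-2}\times D^*_\varepsilon Q,\tag{10}$$
with the contact form $\alpha_{\rm ot}+\lambda_{\mathbb R^{k-1}}+\lambda_Q$.

**Unrolling the core.** Let $\pi:\widetilde Q\to Q$ be the universal cover. By nonpositive curvature, the exponential map $\exp:\mathbb R^m\to\widetilde Q$ at a point is a diffeomorphism whose differential does not decrease lengths. On the cube $[-C,C]^m$, put
$$\widetilde\varphi(\sigma)=\exp(R\sigma),\qquad\varphi=\pi\circ\widetilde\varphi,\qquad R>2C\sqrt m/\varepsilon.$$
Then $\widetilde\varphi$ is an embedding, and
$$|(d\varphi_\sigma^*)^{-1}\tau|<\varepsilon/2\quad\text{for all }\sigma,\tau\in[-C,C]^m.\tag{11}$$

**Ordering the sheets.** We construct a smooth function $c$ on the cube such that $(\varphi,c)$ is injective.

A left-orderable group also has a right-invariant total order. Using one on the deck group, order each fibre of $\pi$ by declaring $gx<hx$ when $g<h$. Right invariance makes this independent of the chosen point $x$ of the fibre. The order is therefore locally constant over $Q$.

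Cover $Q$ by finitely many small evenly covered balls $U_i$, with a subordinate partition of unity $\chi_i$. Only finitely many sheets over $U_i$ meet the image of $\widetilde\varphi$. Number them in increasing order. This gives a locally constant function $c_i$ on $\varphi^{-1}(U_i)$. The smooth function
$$c=\sum_i(\chi_i\circ\varphi)\,c_i$$
is strictly increasing on every fibre of $\varphi$, so $(\varphi,c)$ is injective.

**The hypersurface.** For $\hbar>0$, define a map on $D^2_{\le\pi}\times[-C,C]^{2k-2}\times[-C,C]^{2m}$ by
$$(r,\vartheta,w,\sigma,\tau)\longmapsto\Big(r,\vartheta,\ z=\hbar c(\sigma),\ w,\ q=\varphi(\sigma),\ p=(d\varphi_\sigma^*)^{-1}(\tau-\hbar\cos r\,dc_\sigma)\Big).$$
It is an immersion because $\varphi$ is a local diffeomorphism. It is injective because $(q,z)$ determines $\sigma$, after which $p$ and $r$ determine $\tau$. By (11), its image lies in (10) when $\hbar$ is small.

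The contact form pulls back to
$$\hbar\cos r\,dc+r\sin r\,d\vartheta+\lambda_{\mathbb R^{k-1}}+\tau\cdot d\sigma-\hbar\cos r\,dc=r\sin r\,d\vartheta+\lambda_{\mathbb R^{k-1}}+\tau\cdot d\sigma.$$
After changing the signs of the momenta, this is the form in (F5) with $\nu=k-1+m$. Hence $\mathcal U$ is overtwisted. ∎

## 7. Proof of Corollary C

1. By compactness, every neighbourhood of $\mathcal O\times Q$ contains a set $Y_0\times D_\delta^*Q$, where $Y_0$ is a connected neighbourhood of $\mathcal O$. The orange theorem [HH] says that $Y_0$ is overtwisted; for $\mathcal O=D_{\rm ot}$ this holds by definition. Theorem B gives the first assertion.

   The orange is compact and contractible, so the contact bundle is trivial over it, and hence over a neighbourhood $Y$. Theorem A gives the second assertion.

2. If $\chi(Q)>0$, then $Q$ is $S^2$ or $\mathbb{RP}^2$, and $\pi_2(Q)=\mathbb Z$. If $\chi(Q)\le0$, then $Q$ has a flat or hyperbolic metric, and its fundamental group is left-orderable [BRW]. Apply part 1.

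3. Take $Q=S^2\times\mathbb T^{n-3}$, and let $Y_0$ be a bounded open neighbourhood of $D_{\rm ot}$ in $(\mathbb R^3,\alpha_{\rm ot})$. Then $Y_0\times D_\delta^*Q$ has dimension $2n+1$ and contains the plastikstufe $D_{\rm ot}\times Q$. By Theorem A, it is tight for small $\delta$. ∎
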